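\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\LL}{\mathbb L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\BP}{\Gamma_{\mathrm{BP}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Pools and branch sets of two-phase minimizers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct minimizers of the two-phase Alt--Caffarelli--Friedman functional whose zero set has pools in the strict interior of the domain. The construction works in every dimension $n\ge2$ and for all positive weights. We then prove that the branch set of every minimizer is $(n-2)$-rectifiable, with locally finite $(n-2)$-dimensional Minkowski content. This was previously known only in the plane, and the examples show that it is sharp. The main step is a strong unique continuation theorem, based on the sign conditions at the free boundary.
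\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the set along which the two free boundaries of a two-phase minimizer come apart. We produce such sets in the interior of the domain, in any dimension and for any weights. We also show that they are always rectifiable sets of codimension two with locally finite measure.

Fix $n\ge2$ and $\lambda_\pm>0$. The energy, which goes back to Alt, Caffarelli and Friedman \cite{ACF}, is
\[
J_\Omega(u)=\int_\Omega|\nabla u|^2+\lambda_+^2|\{u>0\}\cap\Omega|+\lambda_-^2|\{u<0\}\cap\Omega| .
\]
We call $u$ a \emph{minimizer} if it has least energy among the $W^{1,2}(\Omega)$ functions with its trace. It is a \emph{local minimizer} if this holds in all smooth subdomains compactly contained in $\Omega$. Put $\Gamma^\pm=\Omega\cap\partial\{\pm u>0\}$. The points of $\Gamma^+\cap\Gamma^-$ are two-phase points, and the other points of $\Gamma^+\cup\Gamma^-$ are one-phase points. The \emph{branch set} $\BP(u)$ consists of the two-phase points that are limits of one-phase points. A \emph{pool} is a component of the interior of $\{u=0\}$ that is compactly contained in $\Omega$ and has one-phase points of both signs on its boundary.

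The basic regularity result is due to De Philippis, Spolaor and Velichkov (see also the introduction of \cite{DSV2}).

\begin{theorem}[\cite{DSV1}]\label{t:DSV}
Near a two-phase point of a local minimizer, $\Gamma^\pm$ are $C^{1,\alpha}$ graphs and $u^\pm$ are $C^{1,\alpha}$ up to them, for some $\alpha>0$. There $|\nabla u^\pm|=\lambda_\pm$ at one-phase points, and $|\nabla u^+|^2-\lambda_+^2=|\nabla u^-|^2-\lambda_-^2\ge0$ at two-phase points.
\end{theorem}

David, Engelstein, Smit Vega Garcia and Toro \cite[Theorem 1.2]{DEST} constructed a minimizer with a pool and interior branch points when $n=2$ and $\lambda_+=\lambda_-=1$. They noted that their argument adapts to $n=3$, but not directly to higher dimensions. We remove both restrictions and control the shape of the pools.

\begin{theorem}[Main Theorem]\label{t:main}
Let $n\ge2$ and $\lambda_\pm>0$. Let $\emptyset\ne K\subset G\subset\subset B\subset\R^{n-1}$, with $K$ compact, $G$ open and $B$ a ball. There is a minimizer $u$ in $\Omega=B\times(-\frac12,\frac12)$ whose free boundaries $\Gamma^\pm$ are graphs of $C^1$ functions $-\frac14<f^-\le f^+<\frac14$ on $B$, with
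\[
K\subset\{f^-<f^+\}\subset\subset G .
\]
In particular every component of the interior of $\{u=0\}$ is a pool, the number of pools can be arbitrarily large, and $\mathcal H^{n-2}(\BP(u))>0$.
\end{theorem}

Analytic free boundaries can be prescribed exactly.

\begin{theorem}\label{t:analytic}
Let $f^-\le f^+$ be real analytic near a closed ball $\overline B\subset\R^{n-1}$. For small $\tau>0$ there is a minimizer in $\{(x,t):x\in B,\ f^-(x)-\tau<t<f^+(x)+\tau\}$ whose free boundaries $\Gamma^\pm$ are the graphs of $f^\pm$.
\end{theorem}

With $f^\pm=\pm\phi^2$, the zero set of any analytic $\phi\not\equiv0$ is therefore a branch set.

\subsection{Comparison with other work on branch points}
Planar solutions with cusps of prescribed order were constructed in \cite{DSV2}, and \cite[Remark 1.3]{DEST} leaves open whether they minimize. They do near the cusp, by Lemma \ref{l:cal}. That lemma is an instance of the classical calibration by a field of translates, used for the Allen--Cahn energy in \cite{AAC}. Our examples perturb solutions of the two-membrane problem, which \cite{DSV1} identifies as the linearization at a branch point. Theorem \ref{t:analytic} is the counterpart for minimizers of \cite[Theorem 5.1]{DEST}, which prescribes $C^2$ free boundaries for almost-minimizers.

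\subsection{The size of the branch set}
Conjecture 1.4 of \cite{DEST} predicts that $\BP(u)$ is locally contained in finitely many Lipschitz $(n-2)$-dimensional submanifolds. Ferreri, Spolaor and Velichkov proved this for $n=2$ by complex-analytic methods \cite{FSV2}, and showed that it fails for variable $C^\infty$ weights. For $n\ge3$ they bounded the Hausdorff dimension by $n-2$, assuming that an analytic hypersurface separates the two phases \cite[Theorem 1.6]{FSV1}. We need no such assumption.

\begin{theorem}\label{t:size}
Let $u$ be a local minimizer in $\Omega\subset\R^n$, with $n\ge2$ and $\lambda_\pm>0$. Then $\BP(u)$ is countably $(n-2)$-rectifiable. For each $D\subset\subset\Omega$ there is $C=C(u,D)$ such that $D\cap\BP(u)$ can be covered by $Cr^{2-n}$ balls of radius $r$, for all $0<r<1$. In particular $\mathcal H^{n-2}(D\cap\BP(u))<\infty$.
\end{theorem}

\begin{remark}
This is the measure-theoretic form of the conjecture, and it matches the theorem of Focardi and Spadaro for the thin obstacle problem \cite{FS}. It falls short of the literal conjecture when $n\ge3$, because we obtain countably many Lipschitz submanifolds and an $\mathcal H^{n-2}$-null remainder. To our knowledge the finite covering is open even for the thin obstacle problem.
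\end{remark}

The difficulty is to exclude contact of infinite order (Theorem \ref{t:finite}). Baouendi and Rothschild \cite{BR} showed that a sign condition on the boundary forces unique continuation for harmonic functions, and Berhanu \cite{Be} extended this to linear analytic equations. We prove a quantitative nonlinear statement of this kind. Our radial test function is closely related to the one behind the frequency gaps of Franceschini and Savin \cite{FrS}. Harmonic approximations, one at each scale, play the part of Almgren's center manifold. Once the order of contact is finite, we follow the method of Naber and Valtorta \cite{NV}, as adapted to frequency functions in \cite{DMSV,FS}.

\section{Hodograph coordinates and a calibration}

Let $d=n-1$ and write $X=(x,t)\in\R^d\times\R$. Balls in $\R^d$ are $B_r(x)$, balls in $\R^n$ are $\bB_r(X)$, with halves $\bB^\pm_r$, and $Q_r=B_r\times(-r,r)$. Fix $\alpha\in(0,\frac12)$ and set
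\[
U=\frac{u^+}{\lambda_+}-\frac{u^-}{\lambda_-},\qquad c_\pm=\lambda_\pm^{-2},\qquad \bar c=\frac{c_++c_-}2,\qquad \Omega^\pm=\{\pm U>0\}.
\]

\begin{definition}
$U$ is a \emph{graphical solution} if $\Omega^+$ and $\Omega^-$ are the regions above and below the graphs of $C^1$ functions $f^+$ and $f^-$, and $U$ is harmonic in $\Omega^\pm$ and $C^1$ up to the graphs, with $\partial_tU>0$. We also require that, for some function $p(x)$,
\begin{equation}\label{e:fb}
|\nabla U|^2=1+c_\pm p\ \text{ on }\Gamma^\pm,\qquad g:=f^+-f^-\ge0,\qquad p\ge0,\qquad pg=0 .
\end{equation}
\end{definition}

These are the conditions of Theorem \ref{t:DSV}. The branch points lie over $\partial\{g>0\}$, where $g=p=0$.

Define the hodograph $h^\pm(x,s)$, for $\pm s\ge0$, by $U(x,h^\pm(x,s))=s$ and $h^\pm(x,0)=f^\pm(x)$. At corresponding points $\nabla U$ equals $P=(P',P_n)=(-\nabla_xh,1)/\partial_sh$. Let
\[
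a(\xi)=\Big(\frac{\xi'}{\xi_n},\ \frac12-\frac{1+|\xi'|^2}{2\xi_n^2}\Big).
\]
Then $a(e_n)=0$, $Da(e_n)=I$ and $a(\nabla h)=(-P',\frac12(1-|P|^2))$. The equations become
\begin{equation}\label{e:hod}
\dv a(\nabla h^\pm)=0\ \text{ for }\pm s>0,\qquad a_n(\nabla h^\pm)=-\tfrac12c_\pm p\ \text{ for }s=0,
\end{equation}
together with $g\ge0$, $p\ge0$ and $pg=0$.

\begin{lemma}\label{l:cal}
Suppose that the hodograph of a graphical solution is defined for $x\in\omega$ and $|s|\le T$. Then $u$ is a minimizer in every Lipschitz domain $\Omega\subset\subset\{x\in\omega,\ h^-(x,-T)<t<h^+(x,T)\}$.
\end{lemma}

\begin{proof}
Let $v$ be a competitor and $V=v^+/\lambda_+-v^-/\lambda_-$. Truncation lowers the energy, so assume $|V|\le T$. Let $\lambda(s)=\lambda_\pm$ for $\pm s>0$, and $\Psi(x,s)=2\int_0^s\lambda(\sigma)^2P(x,\sigma)\,d\sigma$. By \eqref{e:hod}, $2\dv_xP'=\partial_s(1-|P|^2)$ and $\lambda_\pm^2(|P|^2-1)(x,0\pm)=p(x)$. Hence $\dv_x\Psi'=\lambda^2(1-|P|^2)+p$ for $s\ne0$. Mollifying $\Psi$ in $x$, applying the divergence theorem to $\Psi(x,V(X))$ and passing to the limit, we see that
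\[
\int_{\{V\ne0\}}\lambda^2\big(2P\cdot\nabla V+1-|P|^2\big)+p
\]
depends only on the trace of $V$. Here $\lambda=\lambda(V)$ and $P=P(x,V)$. Since $J_\Omega(v)=\int_{\{V\neq0\}}\lambda^2(|\nabla V|^2+1)$, it follows that
\[
J_\Omega(v)=\text{const}+\int_{\{V\ne0\}}\lambda^2|\nabla V-P|^2+\int_{\{V=0\}}p .
\]
Both integrals are nonnegative. Both vanish for $V=U$, because $pg=0$.
\end{proof}

The linearization of \eqref{e:hod}, with a vector field $\kk^\pm\in C^\alpha$ as datum, is
\begin{equation}\label{e:lin}
\begin{gathered}
\Delta w^\pm=\dv\kk^\pm\quad\text{for }\pm s>0,\\
\partial_sw^\pm-\kk_n^\pm=-\tfrac12c_\pm p,\quad g=w^+-w^-\ge0,\quad p\ge0,\quad pg=0\quad\text{for }s=0 .
\end{gathered}
\end{equation}
Let $z^\pm$ solve $\Delta z^\pm=\dv\kk^\pm$ with $\partial_sz^\pm=\kk_n^\pm$ on $s=0$ and $\|z\|_{C^{1,\alpha}}\le C\|\kk\|_{C^\alpha}$. Define $W$ and $v$, for $s\ge0$, by
\begin{equation}\label{e:split}
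(w^\pm-z^\pm)(x,\pm s)=W(x,s)\pm\frac{c_\pm}{2\bar c}\,v(x,s).
\end{equation}
Then \eqref{e:lin} says that $W$ is harmonic with zero Neumann data, and that $v$ solves the thin obstacle problem with obstacle $\psi=z^--z^+$. That is, $\Delta v=0$, and on $s=0$ we have $v\ge\psi$, $\partial_sv\le0$ and $(v-\psi)\partial_sv=0$. Moreover $\partial_sv=-\bar cp$. By R\"uland and Shi \cite[Theorem 1]{RS}, weak solutions of this problem satisfy $\|v\|_{C^{1,\alpha}(\bB^+_{1/2})}\le C(\|v\|_{L^\infty(\bB_1^+)}+\|\psi\|_{C^{1,\alpha}})$ when $\alpha<\frac12$. Therefore
\begin{equation}\label{e:sch}
\|w^\pm\|_{C^{1,\alpha}(\bB^\pm_{1/2})}\le C\sum_\pm\big(\|w^\pm\|_{L^\infty(\bB^\pm_1)}+\|\kk^\pm\|_{C^\alpha(\bB_1^\pm)}\big).
\end{equation}

\section{Existence of pools}

\begin{proof}[Proof of Theorem \ref{t:main}]
Regard $\overline B$ as a subset of a large flat torus $\mathbb T$. Consider \eqref{e:lin} on $\mathbb T\times[-1,1]$, with $w^\pm=0$ at $s=\pm1$. Impose the same Dirichlet condition on $z^\pm$. Then $W=0$ in \eqref{e:split}, and $v$ is the unique solution of a thin obstacle problem. So there is a unique solution $w=\mathcal S\kk$. By the maximum principle and \eqref{e:sch}, $\|\mathcal S\kk\|_{C^{1,\alpha}}\le C\|\kk\|_{C^\alpha}$. By compactness and uniqueness, $\mathcal S$ is continuous from bounded subsets of $C^\alpha$, with the uniform topology, into $C^1$.

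Choose an open $G'$ with $K\subset G'\subset\subset G$. Choose smooth $g_0,p_0\ge0$ on $\mathbb T$ with $g_0p_0=0$, $g_0>0$ on $K$, and $p_0>0$ off $G'$. Let $w_0^-=0$, and let $w_0^+$ be harmonic with values $g_0$ at $s=0$ and $0$ at $s=1$. Then $w_0=\mathcal S(q_0e_n)$, with multiplier $p_0$, where
\[
q_0^\pm(x)=\partial_sw_0^\pm(x,0)+\tfrac12c_\pm p_0(x).
\]
Let $q^\pm$ be trigonometric polynomials close to $q_0^\pm$ in $C^\alpha$. Let $\ell^\pm$ be the harmonic functions on $\mathbb T\times\R$ with $\ell^\pm=0$ and $\partial_s\ell^\pm=-q^\pm$ at $s=0$.

Write $a(e_n+\xi)=\xi+R(\xi)$, so that $R(\xi)=O(|\xi|^2)$. The function $h=s+\epsilon(\ell+w)$ solves \eqref{e:hod}, with gap $\epsilon g$ and multiplier $\epsilon p$, provided that
\[
w=\mathcal S\big(qe_n-\epsilon^{-1}R(\epsilon\nabla(\ell+w))\big).
\]
On a fixed ball of $C^{1,\alpha}$ the term containing $R$ is $O(\epsilon)$ in $C^\alpha$. For small $\epsilon$, Schauder's fixed point theorem in the $C^1$ topology gives a solution in the ball of radius $C(\|q\|_{C^\alpha}+1)$.

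Take $q$ close to $q_0$, and then $\epsilon$ small. Then $(g,p)$ is uniformly close to $(g_0,p_0)$. Hence $g>0$ on $K$, and $p>0$ off $G'$, which forces $g=0$ off $G'$. Since $h$ is $C^1$-close to $s$, it is the hodograph of a graphical solution, and Lemma \ref{l:cal} applies to $\Omega$.

The interior of $\{u=0\}$ is the region between the graphs over $\{g>0\}$, so its components are pools. There are many of them if $K$ meets many components of $G$. Finally, the boundary of the nonempty bounded open set $\{g>0\}\subset\R^d$ projects onto a subset of $\R^{d-1}$ with interior points, so it has positive $\mathcal H^{d-1}$ measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:analytic}]
By the Cauchy--Kovalevskaya theorem, near each graph there is a harmonic function that vanishes on it and has upward normal derivative $1$. Use the first above $f^+$, the second below $f^-$, and $0$ in between. This is a graphical solution with $p=0$, and Lemma \ref{l:cal} applies.
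\end{proof}

\section{Harmonic approximation near a branch point}

From now on $n\ge3$. A graphical solution in $Q_4$ is \emph{$\eta$-flat} if $\|U-t\|_{C^{1,\alpha}(\Omega^\pm)}\le\eta$. By Theorem \ref{t:DSV}, a local minimizer is $\eta$-flat near a branch point, with $\eta$ as small as we like, after a rigid motion and a dilation. For $|x|\le1$ and $r\le\frac12$, the rescaling $U_{x,r}(X)=r^{-1}U((x,f^+(x))+rX)$ is $C(\eta+g(x)/r)$-flat. We measure the contact by the scale invariant quantity
\[
m(x,r)=r^{-d}\int_{B_r(x)}\Big(\frac gr+p\Big),\qquad m(r)=m(0,r).
\]

In this section $U$ is $\eta$-flat. The constants in $\lesssim$ and $O(\cdot)$ may depend on $n,\alpha,\lambda_\pm$ and on the radii and cutoffs involved, and $\eta$ is small in terms of the same data. The letter $\theta$ denotes small positive exponents that depend \emph{only} on $n$ and $\alpha$. By interpolation,
\begin{equation}\label{e:int}
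\sup_{B_{r'}}(g+|\nabla g|+p)\lesssim m(r)^\theta\qquad(r'<r).
\end{equation}

We use the Lie norm on $\mathbb C^n$, given by $\|X+iY\|^2=|X|^2+|Y|^2+2|X\wedge Y|$. Its balls, in $\mathbb C^n$ or $\mathbb C^d$, are written $\LL_r$. It is a complex norm, equal to the Euclidean norm on $\R^n$. With $Z^2=Z\cdot Z$, it satisfies $|(Z-Y)^2|\ge(|Y|-\|Z\|)^2$ for real $Y$ with $|Y|>\|Z\|$. By Poisson's formula, a harmonic function on $\bB_r$ extends holomorphically to $\LL_r$, and is bounded on each smaller Lie ball by a multiple of its $L^1$ norm (see \cite{Sic}).

A \emph{background} in $Q_r$ is a harmonic function $H$ with $\|H-t\|_{L^1(Q_r)}\lesssim\eta$. Its zero set is the graph of a function $f_H$. Its \emph{defect} is
\[
F_H(x)=(\nabla H\cdot\nabla H)(x,f_H(x))-1 .
\]
Both $f_H$ and $F_H$ are holomorphic and $O(\eta)$ on $\LL_{r'}$, for $r'<r$. For a small harmonic $W$ we have, on real or complex domains,
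\begin{equation}\label{e:dF}
F_{H+W}=F_H+\cL_HW+O(\|W\|_{L^1}^2),\qquad \cL_HW=(2\nabla H\cdot\nabla W-bW)(x,f_H(x)),
\end{equation}
where $b=\partial_t(\nabla H\cdot\nabla H)/\partial_tH=O(\eta)$.

\begin{lemma}\label{l:sch}
Let $H$ be a background in $Q_{r_0}$ with hodograph $h_H$, let $r'<r<r_0$, and put
\[
D=\|U-H\|_{L^1(Q_r)}+\|F_H\|_{C^\alpha(B_r)} .
\]
In $Q_{r'}$, the functions $w^\pm=h^\pm-h_H$ and $(U-H)|_{\Omega^\pm}$ are $O(D)$ in $C^{1,\alpha}$, and $p$ is $O(D)$ in $C^\alpha$.
\end{lemma}

\begin{proof}
We have $\dv a(\nabla h_H)=0$, and $a_n(\nabla h_H)=-\frac12F_H$ at $s=0$. So $w^\pm$ solves \eqref{e:lin} with
\begin{equation}\label{e:k}
\kk^\pm=(I-A^\pm)\nabla w^\pm+\tfrac12F_He_n,\qquad A^\pm=\int_0^1Da(\nabla h_H+\tau\nabla w^\pm)\,d\tau .
\end{equation}
Here $I-A^\pm=O(\eta)$ in $C^\alpha$. Apply \eqref{e:sch}, or the interior Schauder estimate, on all small balls, and use $\|w\|_\infty\le\tau\|w\|_{C^{1,\alpha}}+C_\tau\|w\|_{L^1}$. The $C^{1,\alpha}$ norms are finite, so the small terms can be absorbed by the covering lemma of \cite{Sim}. This bounds $w$ in $C^{1,\alpha}$, and hence $p$ in $C^\alpha$, by $\|w\|_{L^1}+\|F_H\|_{C^\alpha}$. To pass between $w$ and $U-H$, use
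\begin{equation}\label{e:wV}
(U-H)(x,h^\pm(x,s))=-w^\pm(x,s)\int_0^1\partial_tH(x,h_H+\tau w^\pm)\,d\tau .\qedhere
\end{equation}
\end{proof}

We obtain backgrounds by removing part of the measure $\nu=\Delta U$, which is given by
\begin{equation}\label{e:nu}
\langle\nu,\zeta\rangle=\sum_\pm\pm\int\zeta(x,f^\pm(x))\sqrt{1+c_\pm p}\,\sqrt{1+|\nabla f^\pm|^2}\,dx .
\end{equation}
Let $\Delta\Phi=\delta_0$, with $\Phi$ a multiple of $|X|^{2-n}$. For a smooth cutoff $\chi(x)$ put
\[
V_\chi=\Phi*(\chi\nu),\qquad H_\chi=U-V_\chi,\qquad F_\chi=F_{H_\chi}.
\]
Testing \eqref{e:nu} with $\chi\cdot(\Phi*\psi)$, for bounded $\psi$ supported in $Q_4$, gives
\begin{equation}\label{e:crude}
\|V_\chi\|_{L^1(Q_4)}\lesssim\sup_{\operatorname{supp}\chi}(g+|\nabla g|+p).
\end{equation}
Thus $H_\chi$ is a background in $Q_r$ whenever $\chi=1$ on $B_r$.

Next we linearize $V_\chi$ around a background $H$. Write $f=f_H$, $\cJ=\sqrt{1+|\nabla f|^2}$, $N=(-\nabla f,1)/\cJ$ and $Y=(y,f(y))$. Set
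\begin{gather*}
\sigma_\chi=g\big(\partial_N\chi-\chi\dv(\nabla f/\cJ)\big)+\tfrac12(c_+-c_-)\chi p\cJ,\\
V'_\chi(X)=\int\big(\chi g\,\partial_{N(y)}+\sigma_\chi\big)\Phi(X-Y)\,dy,
\end{gather*}
where the derivative acts on $Y$. Let
\[
\cT_H[\chi]=\mathsf T(\chi g)+\mathsf S\sigma_\chi
\]
be the mean of the two one-sided traces of $\cL_HV'_\chi$ on the graph of $f$. Here $\mathsf T$ comes from the double layer and $\mathsf S$ from the single layer. Note that $\cT_H[\chi]$ is linear in $\chi$. We use the following classical facts about layer potentials on smooth surfaces (see \cite{Mi}).
\begin{enumerate}
\item[(L1)] On each side of the graph, $V'_\chi$ is bounded in $C^{1,\alpha}$ by $C(\|\chi g\|_{C^{1,\alpha}}+\|\sigma_\chi\|_{C^\alpha})$.
\item[(L2)] $\mathsf S$ has a weakly singular kernel. If $H=t$, then $\mathsf S=0$ and $\mathsf T=(-\Delta)^{1/2}$.
\item[(L3)] The transposes $\mathsf S^*,\mathsf T^*$ are bounded from $C^3_c$ to $C^0$, and depend in a Lipschitz way on $H\in C^8$.
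\end{enumerate}
For (L3), note that $\mathsf S$ and $\mathsf T$ are combinations, with smooth coefficients, of the four boundary integral operators of the graph. Three of these have weakly singular kernels that depend smoothly on $f$. The fourth is the normal derivative of the double layer. By Maue's formula it is a sum of single layer operators composed on both sides with tangential derivatives.

\begin{lemma}\label{l:lin}
Let $H,r,D$ be as in Lemma \ref{l:sch} and let $r_3<r_2<r_1<r$. If $\chi,\chi'$ are supported in $B_{r_1}$ and equal $1$ on $B_{r_2}$, then
\begin{enumerate}
\item[(a)] $\|V_\chi\|_{L^1(Q_4)}\lesssim m(r_1)+D^{3/2}$;
\item[(b)] $F_\chi=\bar cp-\cT_H[\chi]+O(D^{1+\theta})$ on $B_{r_3}$;
\item[(c)] $F_{\chi'}-F_\chi=\cT_H[\chi-\chi']+O(D^{3/2})$ on $\LL_{r_3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:sch}, over $B_{r_1}$ the functions $f^\pm-f$ are $O(D)$ in $C^{1,\alpha}$ and $p$ is $O(D)$ in $C^\alpha$. Expand \eqref{e:nu} to first order in these quantities, and integrate by parts. Up to an error $O(D^{3/2}\|\zeta\|_{C^{1,1/2}})$,
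\begin{equation}\label{e:exp}
\langle\chi\nu,\zeta\rangle=\int\Big(\cJ g\chi\,\partial_t\zeta+\chi\zeta\frac{\nabla f\cdot\nabla g}{\cJ}+\frac{c_+-c_-}2\chi\zeta p\cJ\Big)=\int(\chi g\,\partial_N\zeta+\sigma_\chi\zeta),
\end{equation}
with $\zeta$ evaluated on the graph of $f$. Taking $\zeta=\Phi*\psi$ with $|\psi|\le1$ gives $\|V_\chi-V'_\chi\|_{L^1}\lesssim D^{3/2}$ and $\|V'_\chi\|_{L^1}\lesssim m(r_1)$. This proves (a).

The function $H_\chi-H=(U-H)-V_\chi$ is harmonic in $Q_{r_2}$ and $O(D)$ in $L^1$. So it is $O(D)$, with all its derivatives, in smaller cylinders and Lie balls. The same holds for $H_{\chi'}-H$. Apply \eqref{e:exp} to $\chi-\chi'$ and $\zeta=\Phi(Z-\cdot)$. This gives $H_{\chi'}-H_\chi=V'_{\chi-\chi'}+O(D^{3/2})$ on the smaller Lie balls, and (c) follows from \eqref{e:dF}.

For (b), work in a cylinder between $Q_{r_3}$ and $Q_{r_2}$. There $V_\chi=(U-H)-(H_\chi-H)$ is $O(D)$ in $C^{1,\alpha}(\Omega^\pm)$. Expand the identities $H_\chi+V_\chi=0$ and $|\nabla H_\chi+\nabla V_\chi|^2=1+c_\pm p$, valid on $\Gamma^\pm$, and eliminate $f^\pm-f_{H_\chi}$. We get
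\[
c_\pm p=F_\chi+(2\nabla H\cdot\nabla V_\chi-bV_\chi)(x,f^\pm(x))+O(D^2).
\]
On the regions $\{\pm(t-f)>CD\}\subset\Omega^\pm$, the difference $V_\chi-V'_\chi$ is $O(D)$ in $C^{1,\alpha}$ by (L1), and $O(D^{3/2})$ in $L^1$. By interpolation it is $O(D^{1+\theta})$ in $C^1$. Moving a distance $O(D)$ changes $V_\chi$, $V'_\chi$ and their gradients by $O(D^{1+\alpha})$. We may therefore replace the middle term by the corresponding one-sided trace of $\cL_HV'_\chi$. Averaging over $\pm$ gives (b).
\end{proof}

\begin{lemma}\label{l:boot}
Let $r'<r<r_1<r_0$, and let $\chi$ be supported in $B_{r_1}$ and equal to $1$ on $B_r$. For each small $\tau>0$,
\[
\|V_\chi\|_{L^1(Q_4)}+\|F_\chi\|_{C^\alpha(B_{r'})}\le C_\tau\,m(r_0)^{1-\tau}.
\]
\end{lemma}

\begin{proof}
Write $m=m(r_0)$. Choose finitely many cutoffs $\chi^0,\chi^1,\dots$, supported in $B_{r_0}$ and ending with $\chi$. Arrange that each equals $1$ on a ball that compactly contains the support of the next. Let $D_l$ be the left side of the inequality for $\chi^l$, taken on an intermediate ball. We may assume $\tau<\theta/4$, with $\theta$ from Lemma \ref{l:lin}(b).

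By \eqref{e:int} and \eqref{e:crude}, $V_{\chi^0}$ is bounded in $L^1$ by a positive power of $m$. Where $\chi^0=1$ it is locally bounded in $C^{1,\alpha}(\Omega^+)$, so it is also bounded in $C^1$ by a positive power of $m$. Now $F_{\chi^0}=c_+p+O(\|V_{\chi^0}\|_{C^1(\Omega^+)})$, and all derivatives of $F_{\chi^0}$ are bounded. Hence $D_0\lesssim m^{e_0}$ for some $e_0=e_0(n,\alpha)>0$.

Apply Lemma \ref{l:lin} with $H=H_{\chi^l}$. By (b) and (L3),
\[
\Big|\int\psi F_{\chi^{l+1}}\Big|\lesssim\|\psi\|_{C^3}(m+D_l^{1+\theta})
\]
for test functions $\psi$. Interpolating with the bounds on high derivatives of $F_{\chi^{l+1}}$, and using (a), we obtain $D_{l+1}\lesssim(m+D_l^{1+\theta})^{1-\tau}$. So $D_l\lesssim m^{e_l}$, with $e_{l+1}=(1-\tau)\min\{1,(1+\theta)e_l\}$. This sequence reaches $1-\tau$ after a number of steps that depends only on $n$ and $\alpha$.
\end{proof}

We fix $\tau=\tau(n,\alpha)$ so small that, when such an $H_\chi$ is used as the background in Lemma \ref{l:lin}, all the errors there are $O(m(r_0)^{1+\theta})$, with a new $\theta$.

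\section{Ruling out contact of infinite order}

\begin{theorem}\label{t:finite}
There is $\eta>0$ with the following property. If $U$ is $\eta$-flat and $g+p\not\equiv0$ in $B_{1/8}$, then there are $q<\infty$ and $r_0>0$ such that $m(x,r)\ge r^q$ for all $|x|\le\frac18$ and $r\le r_0$.
\end{theorem}

Put $L(x,r)=\max\{1,\log(1/m(x,r))\}\in[1,\infty]$. The theorem rests on a conditional three-ball inequality.

\begin{proposition}\label{p:three}
There is $c_0=c_0(n,\alpha,\lambda_\pm)>0$ such that the following holds for every $A\ge1$. If $U$ is $\eta$-flat, with $\eta$ small in terms of $A$, then for $|x|\le1$, $R\le\frac14$ and $\rho\le R/4$,
\[
L(x,R)\ge c_0\min\Big\{A\,L(x,4R),\ \frac{L(x,\rho)}{\log(R/\rho)}\Big\}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:finite}, assuming Proposition \ref{p:three}]
Write $\ell(y)=L(y,R/4)$, with $R$ small. There is $y_0\in B_{1/8}$ with $(g+p)(y_0)>0$, so $\ell(y_0)$ is bounded as $R\to0$. Given $|x|\le\frac18$, let $y_*$ minimize
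\[
\log\ell(y)+\beta|y-x|/R
\]
over $\overline B_{1/2}(x)$, where $\beta\ge1$ is chosen below. Comparison with $y_0$ shows that $|y_*-x|\le\frac13$ for small $R$, and that $\ell(y_*)$ is bounded independently of $x$. Also $\ell\ge e^{-5\beta}\ell(y_*)$ on $B_{5R}(y_*)$.

Let $z$ be the point of the segment $[y_*,x]$ at distance $\min\{R/2,|y_*-x|\}$ from $y_*$. Since $B_{R/4}(y_*)\subset B_R(z)$, we have $L(z,R)\le C\ell(y_*)$. Covering $B_{4R}(z)$ by balls of radius $R/4$ gives $L(z,4R)\ge ce^{-5\beta}\ell(y_*)$. Take $A$ to be a large multiple of $e^{5\beta}$. Then the minimum in Proposition \ref{p:three}, applied at $z$, cannot be attained by the first term. Thus
\[
L(z,\rho)\le C_1\ell(y_*)\log(R/\rho)\qquad\text{for all }\rho\le R/4,
\]
with $C_1$ independent of $\beta$. In particular $\ell(z)\le2C_1\ell(y_*)$. Choose $\beta>2\log(2C_1)$. If $|y_*-x|\ge R/2$, this contradicts the minimality of $y_*$. So $z=x$, and the last display proves the theorem.
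\end{proof}

The rest of this section proves Proposition \ref{p:three}. Let $\eps>0$ be small and $\rho_i=e^{-i\eps}$. Let $\chi_i(x)=\chi_0(x/\rho_i)$, where $\chi_0$ is smooth, radially nonincreasing, equal to $1$ on $B_1$ and supported in $B_{\rho_{-1}}$. The test function is
\[
\varphi(x)=|x|^{-\kappa-d},\qquad \kappa\in2\mathbb N-\tfrac12,\quad\kappa\ge1/\eps,
\]
understood as a Hadamard finite part at the origin. Constants may now depend on $\eps$, but never on $\kappa$.

Let $\overline G(\zeta)=\int_{S^{d-1}}G(\zeta\omega)\,d\omega$, and suppose that $\overline G$ is holomorphic for $|\zeta|\le r$. Since $e^{-2\pi i\kappa}=-1$, termwise integration gives
\begin{equation}\label{e:fp}
\text{f.p.}\int_{B_r}\varphi G=\text{f.p.}\int_0^r\zeta^{-\kappa-1}\overline G(\zeta)\,d\zeta=-\frac12\int_{|\zeta|=r}\zeta^{-\kappa-1}\overline G(\zeta)\,d\zeta,
\end{equation}
where $\arg\zeta$ runs from $0$ to $2\pi$. A radial cutoff is an average of indicators of balls, so
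\begin{equation}\label{e:pair}
|\langle\varphi\chi_j,G\rangle|\lesssim\rho_j^{-\kappa}\sup_{|\zeta|\le\rho_{j-1}}|\overline G(\zeta)| .
\end{equation}
The key fact is that $\mathsf T^*\varphi$ has a sign on a curved background, uniformly in $\kappa$. We prove it in the Appendix.

\begin{lemma}\label{l:test}
Let $H$ be a background in $Q_1$ and let $\rho_{13}\le|y|\le\rho_{11}$. Then
\[
\Big|\mathsf T^*(\varphi\chi_9)(y)+\gamma_\kappa\frac{\varphi(y)}{|y|}\Big|\lesssim(1+\eta\kappa)\varphi(y),\qquad|\mathsf S^*(\varphi\chi_9)(y)|\lesssim\eta\,\varphi(y),
\]
where $\gamma_\kappa/\kappa\to1$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:three}]
\emph{Step 1: parameters.} Rescale so that $x=0$ and $R=\frac12$, and write $L(r)=L(0,r)$. Fix $\theta=\theta(n,\alpha)$ small enough to serve in all the estimates below. None of these exponents depends on $\eps$. Put $\eps=\theta^2/(400A)$ and
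\[
\kappa_1=\min\{A\,L(2),\ \theta L(\rho)/\log(9/\rho)\}.
\]
We may assume $m(2)>0$, and we must show $L(\frac12)\ge c\kappa_1$ with $c$ independent of $A$. We choose a large $\kappa_0=\kappa_0(\eps)$, and then $\eta$ small with $\log(1/\eta)\ge\kappa_0$.

Since $|\nabla g|+p\le C\eta$, we have $g(0)/\rho\le C(m(\rho)+\eta)$, and hence $m(\frac12)\le C(m(\rho)+\eta)$. This settles the case $\kappa_1\le\kappa_0$. Otherwise choose an admissible $\kappa\in[\kappa_1-2,\kappa_1]$. Then
\begin{equation}\label{e:small}
m(2)\le e^{-\kappa/A},\qquad (9/\rho)^\kappa m(\rho)^\theta\le1 .
\end{equation}
Choose $I$ with $\rho/9\le\rho_I\le\rho/8$. As $g$ is Lipschitz, $g(0)/\rho\lesssim m(\rho)^\theta$. So the rescalings of $U$ at the scales $\rho_i$, $0\le i\le I+5$, are $\eta'$-flat, where $\eta'=C(\eta+m(\rho)^\theta)$ is as small as we like in terms of $\eps$. By \eqref{e:int},
\[
m_*:=\max_{-2\le i\le I}m(\rho_i)\lesssim m(2)^\theta+m(\rho)^\theta\lesssim e^{-\theta\kappa/A}.
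\]
Let $\Lambda=\kappa^3e^{20\kappa\eps}$. By the choice of $\eps$, the product $\Lambda m_*^\theta$ is as small as we like once $\kappa_0$ is large.

\emph{Step 2: one scale.} Write $H_i=H_{\chi_i}$, $F_i=F_{\chi_i}$ and $\cT_i=\cT_{H_i}$. Let
\[
b_i=\rho_i^{-\kappa}m(\rho_i),\qquad d\mu=\varphi(y)\big(p+g/|y|\big)\,dy,
\]
and define
\[
S_i=\big\langle\varphi\chi_{i+8},\ F_{i+4}+\cT_i[\chi_{i+4}-\chi_{i+12}]\big\rangle .
\]
All the estimates of this step are made after rescaling $\rho_i$ to $1$. Lemmas \ref{l:lin} and \ref{l:boot}, with background $H_i$, give
\begin{equation}\label{e:two}
F_{i+4}=\bar cp-\cT_i[\chi_{i+4}]\ \text{ on }B_{\rho_{i+6}},\qquad F_{i+5}=F_{i+4}+\cT_i[\chi_{i+4}-\chi_{i+5}]\ \text{ on }\LL_{\rho_{i+6}},
\end{equation}
both up to $O(m(\rho_{i-2})^{1+\theta})$.

Next let $\pi=\chi_j-\chi_{j'}$ with $i+4\le j<j'\le i+13$, and let $l\in\{i+8,i+9\}$. We claim that
\begin{equation}\label{e:switch}
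\begin{aligned}
|\langle\varphi\chi_l,\cT_i[\pi]\rangle|&\lesssim\kappa^3\rho_{i+16}^{-\kappa}\,m(\rho_i),\\
|\langle\varphi\chi_l,(\cT_i-\cT_{i+1})[\pi]\rangle|&\lesssim\kappa^3\rho_{i+16}^{-\kappa}\,m(\rho_{i-2})^{1+\theta}.
\end{aligned}
\end{equation}
Split $\varphi\chi_l=\varphi\chi_{i+16}+\varphi(\chi_l-\chi_{i+16})$. For the smooth second piece use (L3). For the first use \eqref{e:pair}: when $y\in\operatorname{supp}\pi$, the kernels of $\mathsf S$ and $\mathsf T$ are holomorphic and bounded on $\LL_{\rho_{i+14}}$, with Lipschitz dependence on $H$. The density $\sigma_\pi$ is also Lipschitz in $H$, and $H_i-H_{i+1}=O(m(\rho_{i-2})^{1-\tau})$ by Lemma \ref{l:boot}. This proves the claim.

Write $\approx$ for equality up to $O(\Lambda m_*^\theta b_{i-2})$. By \eqref{e:pair}, \eqref{e:two} and \eqref{e:switch},
\[
S_{i+1}\approx\big\langle\varphi\chi_{i+9},\ F_{i+4}+\cT_i[\chi_{i+4}-\chi_{i+13}]\big\rangle .
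\]
Subtract this from $S_i$ and use the first identity in \eqref{e:two}. With $\pi_j=\chi_j-\chi_{j+1}\ge0$, we find
\begin{equation}\label{e:tele}
S_i-S_{i+1}\approx\bar c\int\varphi\pi_{i+8}\,p-\langle\varphi\pi_{i+8},\cT_i[\chi_{i+12}]\rangle-\langle\varphi\chi_{i+9},\cT_i[\pi_{i+12}]\rangle .
\end{equation}
In the second term the supports of $\pi_{i+8}$ and $\chi_{i+12}$ are separated, so that term is
\[
O\big(\rho_{i+9}^{-\kappa}m(\rho_{i+11})\big)=O(e^{-2\kappa\eps}b_{i+11}).
\]
For $\kappa_0$ large and $\eta'$ small, Lemma \ref{l:test} shows that the third term, with its sign, is at least
\[
\int\varphi\pi_{i+12}\frac g{|y|}-C\eta'\mu(\{\rho_{i+13}\le|y|\le\rho_{i+11}\}).
\]
Here we use $g\ge0$ and $p\ge0$.

\emph{Step 3: the ends.} Put $\mathcal B=\Lambda(1+\rho_I^{-\kappa}m(\rho)^\theta)$. By \eqref{e:small}, $\mathcal B\le2\Lambda$. We claim that $|S_0|+|S_{I+1}|\lesssim\mathcal B$. By \eqref{e:pair} and \eqref{e:switch}, it is enough to show that $F_{I+5}(\zeta\omega)=O(m(\rho)^\theta)$ for $|\zeta|\le\rho_{I+6}$ and $\omega\in S^{d-1}$.

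Choose $j$ with $0.5\rho\le\rho_j\le0.6\rho$. The function $\zeta\mapsto F_j(\zeta\omega)$ is bounded on the disc of radius $\rho_{j+1}$. By Lemma \ref{l:boot} it is $O(m(\rho)^{1/2})$ on the real diameter. The two-constants theorem makes it $O(m(\rho)^\theta)$ for $|\zeta|\le\rho/8$, with $\theta$ independent of $\eps$. Moreover $H_{I+5}-H_j$ is $O(m(\rho)^{1/2})$ in the rescaled $L^1$ norm, again by Lemma \ref{l:boot}. So $F_{I+5}-F_j=O(m(\rho)^{1/2})$ on $\LL_{\rho_{I+6}}$, and the claim follows.

\emph{Step 4: summation.} Let $\mathcal M=\mu(\{\rho_{I+8}\le|y|\le\rho_{12}\})$, which is finite. For each $y$, the sum of $\rho_i^{-\kappa-d}$ over the $\rho_i\ge|y|$ is at most $2\varphi(y)$. Estimating the regions $|y|>\rho_{12}$ and $|y|<\rho_{I+8}$ trivially, we get
\[
\sum_{i=-2}^{I+11}b_i\lesssim\mathcal M+\mathcal B,\qquad\mu(\{\rho_{I+13}\le|y|\le\rho_{11}\})\lesssim\mathcal M+\mathcal B .
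\]
Sum \eqref{e:tele} over $0\le i\le I$. The positive terms add up to at least $\min\{\bar c,1\}\mathcal M$. Hence
\[
\mathcal M\lesssim\mathcal B+(\eta'+e^{-2\kappa\eps}+\Lambda m_*^\theta)(\mathcal M+\mathcal B).
\]
The factor in front of $\mathcal M$ on the right is small, so $\mathcal M\lesssim\Lambda$. Since $\varphi\ge2^{\kappa+d}$ on $B_{1/2}$,
\[
m(\tfrac12)\le2^{-\kappa}\mathcal M+m(\rho)\le C\kappa^3e^{20\kappa\eps}2^{-\kappa}+e^{-\kappa}\le e^{-\kappa/2}
\]
when $\kappa_0$ is large. Thus $L(\frac12)\ge\kappa_1/4$.
\end{proof}

\section{The proof of Theorem \ref{t:size}}

Let $U$ satisfy the hypotheses of Theorem \ref{t:finite}. Put $k=n-2$ and
\[
\Sigma=\{(x,f^+(x)):|x|\le\tfrac18,\ g(x)=p(x)=0\}.
\]
We prove the conclusions of Theorem \ref{t:size} for $\Sigma$. This suffices for $n\ge3$, since $\BP(u)$ is relatively closed, and near each of its points it is contained in such a set. The case $n=2$ follows by adding a dummy variable. In this section constants may depend on $U$, and $\gamma$ denotes small positive exponents.

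At $X\in\Sigma$ the two one-sided gradients of $U$ are the same unit vector. In \emph{tangent coordinates} at $X$, the origin is $X$ and this vector is $e_n$. In these coordinates $U$ is $Cr^\alpha$-flat at scale $r$. Define
\[
\delta(X,r)=\inf_H\Big\{r^{-n-1}\int_{\bB_r(X)}|U-H|+\sup_{\substack{Z\in\mathbb C^n,\ |Z-X|<r/2\\H(Z)=0}}|\nabla H\cdot\nabla H-1|(Z)\Big\},
\]
where $H$ ranges over the harmonic functions on $\bB_r(X)$. Taking $H$ affine gives $\delta(X,r)\lesssim r^\alpha$. By Lemma \ref{l:sch} and Theorem \ref{t:finite}, $\delta(X,r)\gtrsim r^q$. Restricting $H$ shows that $\delta(X',r')\lesssim\delta(X,r)$ when $r'$ is comparable to $r$ and $|X-X'|+r'\le r/2$.

A \emph{Signorini solution} is a solution of the thin obstacle problem with zero obstacle.

\begin{lemma}\label{l:model}
There are $c>0$ and $M\ge40/c$ with the following property. Let $X\in\Sigma$, let $r$ be small, and put $\delta=\delta(X,r)$. In tangent coordinates rescaled by $r$, there is a Signorini solution $v$ in $\bB_c^+$ with
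\[
\|v\|_{C^{1,\alpha}}\lesssim\delta,\qquad\sup_{B_c}\big(|g-v|+|\bar cp+\partial_sv|\big)\lesssim r^\gamma\delta,\qquad\delta(X,r/M)\lesssim\sup_{\bB^+_{2/M}}|v|+r^\gamma\delta .
\]
\end{lemma}

\begin{proof}
Take $H$ that attains $\delta$ up to a factor $2$. Then $F_H=O(\delta)$ on a complex ball. For some small $c=c(n)$, the Cauchy--Kovalevskaya theorem gives a harmonic $\ell=O(\delta)$ in $\bB_{4c}$ with $\ell=0$ and $\partial_s\ell=F_H$ at $s=0$. By Lemma \ref{l:sch} and \eqref{e:k}, the functions $w^\pm-\ell/2$ are $O(\delta)$ in $C^{1,\alpha}$, and solve \eqref{e:lin} with $\kk=O(r^\alpha\delta)$ in $C^\alpha$. Decompose them as in \eqref{e:split}. This gives $z^\pm=O(r^\alpha\delta)$, a harmonic $W$ that we extend evenly, and a solution $\tilde v$ whose obstacle $\psi$ is $O(r^\alpha\delta)$.

Let $v$ be the Signorini solution in $\bB^+_{2c}$ with boundary values $\tilde v+\sup|\psi|$ on the curved part. The comparison principle gives $|v-\tilde v|\lesssim r^\alpha\delta$. Both functions are $O(\delta)$ in $C^{1,\alpha}(\bB_c^+)$, so interpolation yields the first two estimates.

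For the third, take $M=40/c$ and use $\tilde H=H-W-\ell/2$ as a competitor. By \eqref{e:wV} and \eqref{e:split}, $|U-\tilde H|\lesssim\sup_{\bB^+_{2/M}}|v|+r^\alpha\delta$ on $\Omega^\pm\cap\bB_{1/M}$. The zero set of $U$ has thickness $O(\delta)$ and contributes $O(\delta^2)$ to the integral. By \eqref{e:dF}, on the complex ball,
\[
F_{\tilde H}=F_H-(2\partial_sW+\partial_s\ell)(\cdot,0)+O(r^\alpha\delta)=O(r^\alpha\delta).\qedhere
\]
\end{proof}

Put $r_j=M^{-j}$ and $\delta_j(X)=\delta(X,100r_j/c)$. Let $v_{X,j}$ be the corresponding solution, rescaled so that $r_j$ is the unit of length. It is defined in $\bB^+_{100}$.

These solutions are consistent with each other. Let $X'\in\Sigma\cap\bB_{r_j}(X)$ have horizontal position $x'$ in these coordinates, and let $i\ge0$. Then there is an isometry $\iota$ of $\R^d$, with $\iota(0)=x'$, such that
\begin{equation}\label{e:cons}
\big\|M^iv_{X,j}(\iota(M^{-i}x),M^{-i}s)-v_{X',j+i}(x,s)\big\|_{C^1(\bB^+_{20})}\le C_ir_j^\gamma\big(\delta_j(X)+\delta_{j+i}(X')\big).
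\end{equation}
When $X'=X$ we take $\iota$ to be the identity. To prove \eqref{e:cons}, note that the two systems of tangent coordinates differ by a translation and a rotation of angle $O(r_j^\alpha)$. As a function on $\Gamma^+$, $p$ does not depend on the coordinates, and in both systems $g$ equals $\dist(\cdot,\Gamma^-)$ up to a factor $1+O(r_j^\alpha)$. By Lemma \ref{l:model}, the Cauchy data of the difference on $B_{50}$ therefore obey the bound in \eqref{e:cons}. Now use the H\"older stability of the Cauchy problem (\cite{ARRV} and interpolation). It says that a harmonic function in $\bB_2^+$, with $C^{1,\alpha}$ norm at most $1$ and Cauchy data at most $\tau$, is $O(\tau^\gamma)$ in $C^1(\bB_1^+)$.

For a Signorini solution $v\not\equiv0$ and a point $y$ of $\{s=0\}$, Almgren's frequency is
\[
\cN_v(y,r)=\frac{r\int_{\bB_r^+(y)}|\nabla v|^2}{\int_{S_r}v^2},
\]
where $S_r$ is the curved part of $\partial\bB_r^+(y)$. Since $v\,\partial_sv$ and $\nabla_xv\,\partial_sv$ vanish on $\{s=0\}$, the usual identities hold at every such $y$:
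\begin{equation}\label{e:freq}
\partial_r\cN_v=\frac{2\int_{S_r}\big((Z-y)\cdot\nabla v-\cN_vv\big)^2}{r\int_{S_r}v^2},\qquad r\,\partial_r\log\Big(r^{-d}\int_{S_r}v^2\Big)=2\cN_v .
\end{equation}
Also, the even extension of $v^2$ is subharmonic. Let $a_j(X)$ be the $L^2$ mean of $v_{X,j}$ over the curved part of $\partial\bB_{10}^+$, and put $\cN_j(X)=\cN_{v_{X,j}}(0,10)$.

\begin{lemma}\label{l:double}
For all large $j$, uniformly on $\Sigma$, we have $\cN_j\lesssim1$ and $\delta_{j-1}\lesssim\delta_j\lesssim a_j$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:model}, $a_j\lesssim\delta_j$ and $\delta_{j+1}\lesssim a_j+r_j^\gamma\delta_j$. Let $j_1$ be large. Since $r_j^q\lesssim\delta_j\lesssim1$, there is $j\in[j_1,2j_1]$ with $\delta_{j+1}\ge M^{-3q}\delta_j$. For this $j$ we get $a_j\ge c_1\delta_j$. Comparing the radii $10$ and $20$ in \eqref{e:freq} gives $\cN_j\le\Lambda_1$. Here $c_1$ and $\Lambda_1$ do not depend on $j_1$ or $X$.

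Suppose that $a_j\ge\vartheta\delta_j$ and $\cN_j\le\Lambda_1+1$ at some $j\ge j_1$. If $j_1$ is large in terms of $\vartheta$, then \eqref{e:cons} and \eqref{e:freq} give
\[
a_{j+1}\ge\tfrac12M^{-\Lambda_1-1}a_j,\qquad\cN_{j+1}\le\cN_j+C_\vartheta r_j^\gamma,
\]
while $\delta_{j+1}\le Ca_j$ with $C$ independent of $\vartheta$. So $a_{j+1}\ge\vartheta\delta_{j+1}$ if we take $\vartheta=\min\{c_1,M^{-\Lambda_1-1}/(2C)\}$. The errors $C_\vartheta r_j^\gamma$ sum to less than $1$ for large $j_1$, so the induction continues for ever. Finally $\delta_{j+1}\gtrsim a_{j+1}\gtrsim a_j\gtrsim\delta_j$.
\end{proof}

The normalized solutions $v=v_{X,j}/a_j(X)$ thus lie in a $C^1$-compact family of nonzero Signorini solutions. By unique continuation, the denominator of $\cN_v(y,r)$ is bounded below on this family when $|y|\le1$ and $r$ lies in a compact subset of $(0,10]$. Since $\delta_{j+i}(X')\le C_i\delta_{j-1}(X)$, \eqref{e:cons} gives
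\begin{equation}\label{e:NN}
|\cN_{j+i}(X')-\cN_v(x',10M^{-i})|\le C_ir_j^\gamma\qquad\text{for }X'\in\Sigma\cap\bB_{r_j}(X).
\end{equation}
By the case $i=0$, we may change $\cN_j$ by $O(r_j^\gamma)$ to make it a Borel function. Put $\Theta_j=\cN_j+Cr_j^\gamma$ with $C$ large. Then $\Theta_j$ is nonnegative, bounded and decreasing in $j$, and
\begin{equation}\label{e:drop}
\cN_v(x',10)-\cN_v(x',10/M)+r_j^\gamma\le\Theta_j(X')-\Theta_{j+1}(X').
\end{equation}
We also note a consequence of Lemma \ref{l:model}. If $v$ and $x'$ converge along a sequence with $j\to\infty$, then the Cauchy data of the limit function vanish at the limit point.

\begin{lemma}\label{l:pinch}
Let $X\in\Sigma$ and $\Sigma'=\Sigma\cap\bB_{r_j}(X)$.
\begin{enumerate}
\item[(a)] For large $j$ and every finite measure $\mu$ on $\Sigma'$, there is a $k$-plane $\Pi$ with
\[
\int\dist(\cdot,\Pi)^2\,d\mu\lesssim r_j^2\int(\Theta_j-\Theta_{j+1})\,d\mu .
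\]
\item[(b)] Given $i\ge1$ and $\vartheta>0$, there is $\tau>0$ such that the following holds for large $j$ and all $E$. Suppose that $\{E-\tau\le\Theta_{j+i}\le\Theta_j\le E\}\cap\Sigma'$ is not contained in the $r_{j+i}$-neighborhood of any $(k-1)$-plane. Then $\Theta_{j+i}\ge E-\vartheta$ on $\Sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal A=\bB_8^+\setminus\bB_3^+$. Define $\mathcal E:\R^d\times\R\to L^2(\mathcal A)$ by $\mathcal E(y,\sigma)=y\cdot\nabla_xv+\sigma v$. For $X'\in\Sigma'$ put $\xi=(x',\cN_v(x',10))$. Integrate \eqref{e:freq} from $10/M$ to $10$, and use \eqref{e:drop} and the boundedness of the frequency. This gives
\[
\|Z\cdot\nabla v-\mathcal E\xi\|_{L^2(\mathcal A)}^2\lesssim\Theta_j(X')-\Theta_{j+1}(X').
\]
The mean minimizes the mean square deviation. So, if $\bar\xi$ is the $\mu$-mean of $\xi$, then $\int\|\mathcal E(\xi-\bar\xi)\|^2d\mu\lesssim\int(\Theta_j-\Theta_{j+1})\,d\mu$.

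We claim that $\mathcal E$ has two singular values bounded below, for large $j$. Otherwise some limit $v\not\equiv0$ has $\dim\ker\mathcal E\ge d$. The kernel does not contain $(0,1)$, so $\nabla_xv=v\,e$ for some $e\in\R^d$. By analyticity $v=\exp(e\cdot x)\psi(s)$, with $\psi''+|e|^2\psi=0$. The Cauchy data of $v$ vanish at the origin, so $\psi\equiv0$, a contradiction.

Hence $\dist(\xi-\bar\xi,\Pi_0)\lesssim\|\mathcal E(\xi-\bar\xi)\|$ for a subspace $\Pi_0$ of dimension $d-1=k$. Project onto $\R^d$. Since $\Sigma'$ lies within $Cr_j^{1+\alpha}$ of the tangent plane at $X$, and $r_j^{2\alpha}\le\Theta_j-\Theta_{j+1}$, (a) follows.

(b) Suppose not, and pass to the limit along counterexamples with $\tau\to0$ and $j\to\infty$. By \eqref{e:NN} we obtain $v\not\equiv0$ and affinely independent points $y_0,\dots,y_k\in\R^d$, with $\cN_v(y_l,\cdot)=E$ on $[10M^{-i},10]$. We also obtain a point $x'$ at which the Cauchy data vanish and $\cN_v(x',10M^{-i})\le E-\vartheta$. By \eqref{e:freq} and analyticity, $(Z-y_l)\cdot\nabla v=Ev$ everywhere. So $v$ is invariant along the plane $\Pi$ through the $y_l$, and is $E$-homogeneous about each point of $\Pi$. If $x'\notin\Pi$, the Cauchy data vanish on an open subset of $\R^d$, and $v\equiv0$. If $x'\in\Pi$, its frequency is $E$. Both are contradictions.
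\end{proof}

For a measure $\mu$ on $\R^n$ let $\beta^2_\mu(Y,s)=\inf_\Pi s^{-k-2}\int_{\bB_s(Y)}\dist(\cdot,\Pi)^2d\mu$, where the infimum is over $k$-planes. We use two published theorems.

The first is the discrete Reifenberg theorem \cite[Theorem 3.4]{NV}. Let the balls $\bB_{s_l}(X_l)\subset\bB_2$ be disjoint, with $X_l\in\bB_1$, and let $\mu$ have mass $s_l^k$ at $X_l$. There are dimensional constants $\eps_0,C_0$ such that $\mu(\bB_1)\le C_0$ whenever
\[
\int_{\bB_r(Y)}\int_0^r\beta_\mu^2(Y',s)\,\frac{ds}s\,d\mu(Y')\le\eps_0r^k\qquad\text{for all }\bB_r(Y)\subset\bB_2 .
\]
The second is due to Azzam and Tolsa \cite{AT}. If $\mu=\mathcal H^k|_\Sigma$ is finite and $\int_0^1\beta_\mu^2(Y,s)\,ds/s<\infty$ for $\mu$-a.e.\ $Y$, then $\Sigma$ is $k$-rectifiable.

\begin{lemma}\label{l:pack}
There are $\vartheta,C_1>0$ with the following property. Let $j$ be large. Take finitely many points $X_l\in\Sigma\cap\bB_{r_j}(X)$ and integers $j_l\ge j$, such that the balls $\bB_{r_{j_l}/5}(X_l)$ are disjoint and $\Theta_j(X_l)-\Theta_{j_l}(X_l)\le\vartheta$. Then $\sum_lr_{j_l}^k\le C_1r_j^k$.
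\end{lemma}

\begin{proof}
Let $\mu$ have mass $(r_{j_l}/10)^k$ at $X_l$. Call a ball \emph{crowded} if it contains at least two of the $X_l$. In a crowded ball of radius $s$, every $X_l$ has $r_{j_l}\le10s$. On a ball that is not crowded, $\beta_\mu=0$. Put $W_i(X_l)=(\Theta_{i-1}-\Theta_i)(X_l)$ for $j<i\le j_l$, and $W_i(X_l)=0$ otherwise. Then $\sum_iW_i\le\vartheta$. Lemma \ref{l:pinch}(a), at the scale $r_{i-1}$, gives
\[
\beta_\mu^2(Y,s)\lesssim s^{-k}\int_{\bB_s(Y)}W_i\,d\mu\qquad\text{for }Y\in\operatorname{supp}\mu,\quad r_{i+1}<s\le r_i,\quad i>j .
\]
We show that crowded balls of radius $s\le r_{j+1}/2$ have mass at most $C_0s^k$. This is vacuous for tiny radii. Suppose it holds up to the radius $s\le r_{j+1}/4$. By covering, it holds up to $8s$ with $CC_0$ in place of $C_0$. By Fubini's theorem, the double integral in the discrete Reifenberg theorem is then at most $C'C_0^2\vartheta r^k$ for $r\le4s$. If $\vartheta$ is small, that theorem applies to the restriction of $\mu$ to any crowded ball of radius at most $2s$, which completes the induction. To finish, cover $\bB_{r_j}(X)$ by boundedly many balls of radius $r_{j+1}/2$.
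\end{proof}

\begin{proof}[Proof of Theorem \ref{t:size}]
Take $\vartheta$ and $C_1$ from Lemma \ref{l:pack}. Let $\rho=M^{-i}$, with $i$ large and chosen below, and take $\tau$ from Lemma \ref{l:pinch}(b). We use only large generations $j$ that are multiples of $i$, and we fix a last generation $j_*$. A \emph{piece of generation $j$} is a subset of $\Sigma\cap\bB_{r_j}(X)$, for some $X\in\Sigma$. Its \emph{cost} is $r_j^k$.

\emph{Claim.} Let $S$ be a piece of generation $j\le j_*$ on which $\Theta_j\le E$. Then $S$ is a union of pieces of total cost at most $Cr_j^k$, each of which either has generation $j_*$, or has a generation $j'<j_*$ and satisfies $\Theta_{j'}\le E-\tau$. Here $C$ does not depend on $j_*$.

Call a ball of radius $r_{j'}$ \emph{bad} if the points of $S$ in it with $\Theta_{j'+i}>E-\tau$ lie in the $r_{j'+i}$-neighborhood of a $(k-1)$-plane. Start with $\bB_{r_j}(X)$. At generation $j'$, stop the balls that are bad, and stop all the balls if $j'=j_*$. The centers of generation $j'+i$ are a maximal $r_{j'+i}$-separated subset of the part of $S$ not covered by the balls stopped so far. Each of these centers lies in a ball of generation $j'$ that is not bad, so $\Theta_{j'+i}\ge E-\vartheta$ there, by Lemma \ref{l:pinch}(b). The stopped balls cover $S$, and their fifths are disjoint. By Lemma \ref{l:pack}, their total cost is at most $C_1r_j^k$.

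Consider a stopped ball of generation $j'<j_*$. Its points of $S$ with $\Theta_{j'+i}\le E-\tau$ form at most $C\rho^{-n}$ pieces of generation $j'+i$, and these are as required. Its other points of $S$ form at most $C\rho^{1-k}$ pieces of generation $j'+i$. The pieces of this second kind have total cost at most $CC_1\rho\,r_j^k$, and we choose $i$ so that $CC_1\rho\le\frac12$. Repeat the construction on each of them. The process ends by generation $j_*$, and summing a geometric series proves the claim.

Since $0\le\Theta_j\le C$, a bounded number of applications of the claim leaves only pieces of generation $j_*$. Hence, for small $r$ and all $r'<r$, the set $\Sigma\cap\bB_r(X)$ can be covered by $C(r/r')^k$ balls of radius $r'$. This is the covering estimate.

In particular $\mu=\mathcal H^k|_\Sigma$ satisfies $\mu(\bB_r(X))\lesssim r^k$. By Lemma \ref{l:pinch}(a) and Fubini's theorem, for large $j_0$,
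\[
\int\int_0^{r_{j_0}}\beta^2_\mu(Y,s)\,\frac{ds}s\,d\mu(Y)\lesssim\sum_{j\ge j_0}\int(\Theta_j-\Theta_{j+1})\,d\mu<\infty .
\]
By \cite{AT}, $\Sigma$ is rectifiable.
\end{proof}

\section{Appendix: proof of Lemma \ref{l:test}}

Dilate so that $|y|=1$. Constants may depend on $\eps$.

\subsection{The flat case}
The Fourier transform of homogeneous distributions gives, away from the origin,
\[
(-\Delta)^{1/2}\varphi=\frac{2\,\Gamma(\frac{\kappa+d+1}2)\,\Gamma(-\frac\kappa2)}{\Gamma(\frac{\kappa+d}2)\,\Gamma(-\frac{\kappa+1}2)}\,\frac\varphi{|x|}
=\frac{2\,\Gamma(\frac{\kappa+d+1}2)\,\Gamma(\frac{\kappa+3}2)}{\Gamma(\frac{\kappa+d}2)\,\Gamma(\frac{\kappa+2}2)}\cot\frac{\pi\kappa}2\ \frac\varphi{|x|}.
\]
For $\kappa\in2\mathbb N-\frac12$ the cotangent is $-1$. So the right side is $-\gamma_\kappa\varphi/|x|$, and $\gamma_\kappa/\kappa\to1$ by Stirling's formula. The function $\varphi(1-\chi_9)$ is at most $|x|^{-d}$ and vanishes on $B_{e^{\eps}}$, so its contribution at $y$ is $O(1)$. It remains to bound $(\mathsf T^*-(-\Delta)^{1/2})(\varphi\chi_9)(y)$ by $C\eta\kappa$, and $\mathsf S^*(\varphi\chi_9)(y)$ by $C\eta$.

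\subsection{The kernels}
Let $X=(z,f(z))$ with $z\in\LL_{e^{2\eps}}$, let $Y=(y,f(y))$, and let $\omega_n=|S^{n-1}|$. The kernel of $\mathsf S$ is
\[
K_{\mathsf S}(z,y)=\frac2{\omega_n}\,\frac{\nabla H(X)\cdot(X-Y)}{((X-Y)^2)^{n/2}}+\frac{b}{(n-2)\,\omega_n\,((X-Y)^2)^{n/2-1}} .
\]
The kernel $K_{\mathsf T}$ is its derivative in $Y$ along $N(y)$. The kernel of $(-\Delta)^{1/2}$ is $K_0=-\frac2{\omega_n}((z-y)^2)^{-n/2}$.

Lie balls are convex, and $\nabla H(X)$ is parallel to $(-\nabla f(z),1)$. By Taylor's formula, the quantities
\[
\nabla H(X)\cdot(X-Y),\qquad N(y)\cdot(X-Y),\qquad(X-Y)^2-(z-y)^2
\]
are all $O(\eta|z-y|^2)$. Therefore, whenever $|z-y|\lesssim\Delta$ and $|(z-y)^2|\gtrsim\Delta^2$,
\begin{equation}\label{e:ker}
|K_{\mathsf S}|\lesssim\eta\Delta^{2-n},\qquad|K_{\mathsf T}-K_0|\lesssim\eta\Delta^{-n}.
\end{equation}

\subsection{Spherical means}
We claim that the spherical means of these kernels in $z$ extend holomorphically to the unit disc, with
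\begin{equation}\label{e:mean}
|\overline{K_{\mathsf S}}(\zeta)|\lesssim\eta\log\frac4{|1-\zeta^2|},\qquad|\overline{(K_{\mathsf T}-K_0)}(\zeta)|\lesssim\frac\eta{|1-\zeta^2|^2}.
\end{equation}
Here the bar denotes the spherical mean, as in \eqref{e:fp}. Write $\omega=y\cos\vartheta+\omega'\sin\vartheta$, with $\omega'\perp y$ a unit vector, so that $d\omega=\sin^{d-2}\vartheta\,d\vartheta\,d\omega'$. For $\operatorname{Im}\zeta\ge0$, replace the path $0\le\vartheta\le\pi$ by
\[
\vartheta=s-i\eps\sin s,\qquad0\le s\le\pi .
\]
On this path $z=\zeta\omega$ has Lie norm $|\zeta|e^{\eps\sin s}\le e^\eps$, and
\[
(z-y)^2=(1-\zeta e^{i\vartheta})(1-\zeta e^{-i\vartheta}).
\]
Let $\Delta=\min\{|1-\zeta|+s,\ |1+\zeta|+\pi-s\}$. Then $|z-y|\lesssim\Delta$, and we check that each factor is $\gtrsim\Delta$.

For $\zeta$ in the closed upper half-disc, the factors vanish only at $(\zeta,s)=(1,0)$ and $(-1,\pi)$. For the first factor this is seen from the argument of $\zeta e^{i\vartheta}$, and for the second from the modulus of $\zeta e^{-i\vartheta}$. Near $(1,0)$ write $\zeta=e^{i\psi}$, with $\psi$ in the closed first quadrant. The factors are then comparable to $|\psi\pm\vartheta|$, where $\vartheta=(1-i\eps)s+O(s^3)$. The line $(1-i\eps)\R$ meets that quadrant only at $0$, so $|\psi\pm\vartheta|\gtrsim|\psi|+s$. The point $(-1,\pi)$ is symmetric, and elsewhere we use compactness.

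So \eqref{e:ker} holds on the deformed path. The parameter set is simply connected, so the powers have continuous branches. Integrating \eqref{e:ker} against $\sin^{d-2}s\,ds$, with $n=d+1$, gives \eqref{e:mean} in the upper half-disc. The conjugate path gives it in the lower half-disc. For small $\zeta$, Cauchy's theorem shows that both deformed integrals equal the original one. All three are analytic along $(-1,1)$, so they agree there and define one holomorphic function. This proves the claim.

\subsection{Conclusion}
Write $\varphi\chi_9=\varphi\psi_0+\psi$, where $\psi_0$ is a radially nonincreasing cutoff that equals $1$ on $B_{1-2/\kappa}$ and is supported in $B_{1-1/\kappa}$. We can arrange that $|\nabla^l\psi|\lesssim\kappa^l$.

For $\varphi\psi_0$, use \eqref{e:fp} and \eqref{e:mean} on circles of radius $r\in[1-2/\kappa,1-1/\kappa]$, where $r^{-\kappa}\lesssim1$. The contribution is $O(\eta\kappa)$ for $K_{\mathsf T}-K_0$ and $O(\eta)$ for $K_{\mathsf S}$.

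For $\psi$, \eqref{e:ker} at real points gives $\mathsf S^*\psi(y)=O(\eta)$. To treat $\mathsf T^*-(-\Delta)^{1/2}$, split $\psi$ smoothly at distance $1/\kappa$ from $y$. The far part contributes at most $C\eta\int_{|x-y|>1/\kappa}|x-y|^{-d-1}dx\lesssim\eta\kappa$. For the near part, dilate by $\kappa$ about $Y$. The dilated background is within $O(\eta)$ of $t$ in $C^8$, and the dilated test function is bounded in $C^3$. By (L2) and (L3) the contribution is $O(\eta)$ after the dilation, and so $O(\eta\kappa)$ before it. \qed

\end{document}
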